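# Uniqueness of steady vortex patches and plasma equilibria in planar convex domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a bounded convex planar domain carries, for each admissible area, exactly one steady vortex patch of the form $\{\psi>\kappa\}$. The patch is convex and is the unique maximizer of the kinetic energy. We assume no smallness, connectedness, regularity or stability of the patch, and no smoothness of the domain. The same proof gives uniqueness for Temam's plasma problem in every bounded convex planar domain.

## 1. Introduction

Let $\Omega\subset\mathbb R^2$ be a bounded convex domain and let $0\le p\le1$. Put $f(s)=s_+^p$, with $f=1_{(0,\infty)}$ when $p=0$. Given $I>0$, we seek a function $u$ and a constant $\kappa>0$ such that
$$-\Delta u=f(u)\ \text{ in }\Omega,\qquad u+\kappa\in H^1_0(\Omega),\qquad \int_\Omega f(u)=I. \tag{1}$$
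Write $D=\{u>0\}$, and let $R_\Omega$ be the inverse of the Dirichlet Laplacian $-\Delta$. For $p=0$, the function $\psi=u+\kappa$ is the stream function of a steady vortex patch $D$ of area $I$. For $p=1$, problem (1) is, after a dilation, Temam's model of a confined plasma.

### Known results

Turkington [22] constructed patches by maximizing the kinetic energy. Cao, Guo, Peng and Yan [7] proved uniqueness of concentrating patches in convex domains, that is, in the regime $I\to0$.

The best result we know for general $I$ is due to Cao, Wang and Wang [8]. They show that energy maximizers have analytic boundary and that a convex domain has *finitely many* maximizers of each area. In smooth convex domains they obtain a unique maximizer when $I$ is close to $0$ or to $|\Omega|$.

For the plasma problem $-\Delta u=\lambda u_+$, Temam [21] proved existence, and uniqueness for $\lambda<\lambda_2(\Omega)$. Schaeffer [20] showed that uniqueness can fail in nonconvex domains. See [3, 2] for other exponents and for uniqueness in restricted parameter ranges.

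### New results

For $p<1$, let $v_\Omega\in H_0^1(\Omega)$ be the positive solution of $-\Delta v=v^p$. It is unique [5] and increases with $\Omega$.

**Theorem.** *Let $\Omega\subset\mathbb R^2$ be any bounded convex domain, $0\le p\le1$ and $I>0$.*

1. *Problem (1) has at most one solution. It has one if and only if*
$$I<\int_\Omega v_\Omega^p\quad(p<1),\qquad\qquad \lambda_1(\Omega)<1\quad(p=1). \tag{2}$$
2. *The solution has exactly one critical point, a nondegenerate maximum. All its level curves in $\Omega$, including the free boundary $\partial D$, have positive curvature.*

**Corollary A.** *For every $I\in(0,|\Omega|)$ there is exactly one set $D$ of area $I$ such that $D=\{R_\Omega1_D>\kappa\}$ for some $\kappa$. This set is convex. The function $1_D$ is the only maximizer, and the only $L^1$-local maximizer, of $\frac12\int\rho R_\Omega\rho$ on $\{0\le\rho\le1,\ \int\rho=I\}$.*

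Indeed, a maximizer exists by weak compactness. A local maximizer $\rho$ maximizes the linear functional $\rho'\mapsto\int\rho'R_\Omega\rho$. Since $\Delta R_\Omega\rho=0$ a.e. on each level set of $R_\Omega\rho$, it is a patch of the stated form.

By the maximum principle, every steady patch that is a Jordan domain compactly contained in $\Omega$ and bounded by a streamline also has this form. In smooth convex domains all these patches are therefore nonlinearly stable, by Burton's theorem on strict maximizers [6]. We do not treat patches whose boundary components lie on different levels of the stream function, such as annular patches in a disc.

**Corollary B.** *For every $\lambda>\lambda_1(\Omega)$ and $I>0$, there is exactly one $u$ that is constant on $\partial\Omega$ and satisfies $-\Delta u=\lambda u_+$ and $\lambda\int u_+=I$.*

This follows by dilation, since $\lambda>\lambda_1$ forces a negative boundary value. For $\lambda\le\lambda_1$ the problem is linear and uniqueness is classical.

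### Method

We compare an arbitrary solution with convex solutions having the same boundary flux measure. This strategy comes from the recent proofs of Dancer's conjecture for the planar Lane–Emden equation [9, 1], which build on Mira [18] and on Minkowski problems in the style of [14, 10]. Those proofs use the known uniqueness of ground states and a scaling symmetry. Neither is available here: uniqueness of maximizers is part of the problem, and scaling changes $\kappa$.

We use two new ingredients.

- In the coordinates given by the flow angle and the pressure, the second variation becomes a Wirtinger-type form on a cylinder (Section 3). This gives nondegeneracy and a monotone family of comparison solutions (Section 4).
- The difference between the Airy stress field of an arbitrary solution and that of the tangent comparison solution is an orientation-reversing map (Section 5). This replaces the index argument of [9, 1] and requires no regularity of the free boundary.

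The equation for the flow angle is known; see for example [12]. Approximating only near $\partial\Omega$ to handle rough domains is an idea from [1].

Besides standard elliptic theory [11], we use three classical results. Put $b=(1-p)/2$.

**(T1)** If $D$ is a bounded convex planar domain and $u\in H^1_0(D)$ is a positive solution of $-\Delta u=u^p$, then $u^b$ (or $\log u$ if $p=1$) has negative definite Hessian in $D$. Concavity is in [17, 4, 15], and strictness follows from [16].

**(T2)** Let $\zeta\in W^{2,r}_{\rm loc}$, $r>2$, be a nontrivial solution of $\Delta\zeta+\mathbf a\cdot\nabla\zeta+c\zeta=0$ with bounded coefficients in a planar domain. At a common zero of $\zeta$ and $\nabla\zeta$, these are asymptotic to a nonzero homogeneous harmonic polynomial of degree at least two and to its gradient [13].

**(T3)** Let $\varpi$ be the density of harmonic measure at $0$ of a convex domain lying between two fixed discs centred at $0$. Then the length of $\{\varpi<\varepsilon\}$ tends to $0$ with $\varepsilon$, uniformly in the domain. This follows from Lavrentiev's theorem [19, Chapter 7].

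## 2. Preliminaries

A *solution* is a pair $(\Omega,u)$ satisfying (1) for some $I,\kappa>0$. We extend $u$ by $-\kappa$ outside $\Omega$. Solutions *converge* if the domains converge in the Hausdorff sense and the functions converge uniformly.

If $I$ and $\operatorname{diam}\Omega$ are bounded, then $u+\kappa$ and $f(u)$ are bounded in $L^2$, hence in $L^\infty$. Barriers at supporting lines and interior estimates then bound the Lipschitz norm of $u$. Uniform limits satisfy the equation; for $p=0$, use that $\Delta u=0$ a.e. on $\{u=0\}$. The convergence holds in $C^{1,\alpha}_{\rm loc}$, and smoothly off $\{u=0\}$.

For every solution,
$$c\cdot\nabla u\to0\ \text{ at }\partial\Omega\quad\Longrightarrow\quad c=0. \tag{3}$$
To see this, slide a small disc in the direction $c\ne0$ until it touches $\partial\Omega$ at $x_0$. Hopf's lemma gives $(u+\kappa)(x_0-\varepsilon c)\ge c'\varepsilon$ with $c'>0$.

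### Angle and pressure

Let $F(s)=s_+^{p+1}/(p+1)$, $n=(\cos\theta,\sin\theta)$ and $\tau=n^\perp=(-\sin\theta,\cos\theta)$. Put $q=|\nabla u|$ and $P=\frac12q^2+F(u)$. Where $q>0$, write
$$\nabla u=-q\,n(\theta),\qquad k=\partial_\tau\theta,\qquad h=x\cdot n.$$
Thus $k$ is the curvature of the level curves. The symmetry of $D^2u$ and the equation give, a.e.,
$$\partial_\tau q=q\,\partial_n\theta,\qquad \partial_nq=f(u)-qk,\qquad \nabla P=q^2(\nabla\theta)^\perp. \tag{4}$$
Hence $\operatorname{div}(q^2\nabla\theta)=0$. Since $q$ is Hölder continuous, $\theta\in C^{1,\alpha}$. By (4), $q$ is then Lipschitz, so $u\in C^{1,1}$ and $\theta,P\in W^{2,r}$ for all $r<\infty$. These bounds hold locally in $\{q>0\}$ and are uniform along convergent sequences of solutions.

Where also $\nabla\theta\neq0$, the functions $(\theta,P)$ are orthogonal coordinates, with $d\theta\,dP=q^2|\nabla\theta|^2dx$. Subscripts $\theta,P$ denote derivatives in these coordinates. We have
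$$u_P=\frac{k}{q|\nabla\theta|^2},\qquad h_P=-\frac{u_P}q,\qquad qq_P=1-f(u)u_P. \tag{5}$$

### Linearization

Suppose $\nabla u\ne0$ on $\{u=0\}$. Let $V=f'(u)$; for $p=0$ this means the measure $q^{-1}d\ell$ on $\partial D$, where $d\ell$ is arclength. Set
$$L=-\Delta-V,\qquad Q(\varphi)=\int_\Omega|\nabla\varphi|^2-\int V\varphi^2,\qquad z=x\cdot\nabla u.$$
The form $Q$ is bounded on $H^1$, and
$$L\partial_iu=0,\qquad Lu=(1-p)f(u),\qquad Lz=2f(u).$$
We call the functions $c\cdot\nabla u$ *translations*.

Testing $L(qn)=0$ with multiples of $n$ gives $Lq=-q|\nabla\theta|^2$. Throughout, $\zeta$ denotes $\varphi/q$. The equation $L\varphi=0$ becomes
$$\operatorname{div}(q^2\nabla\zeta)+q^2|\nabla\theta|^2\zeta=0,\quad\text{that is,}\quad (q^4\zeta_P)_P+\zeta_{\theta\theta}+\zeta=0. \tag{6}$$
So $\zeta\in W^{2,r}_{\rm loc}$, (T2) applies to it across the free boundary, and $L$ has unique continuation.

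Translations correspond to $\zeta=-c\cdot n$. Subtracting one leaves $\zeta_P$ unchanged. If $\zeta_P(x_0)=0$, we can therefore arrange that $\zeta(x_0)=0$ and $\nabla\zeta(x_0)=0$.

Since $L(u-bz)=0$, the function $w=u/q+bh$ solves (6). By (4), $\det D^2u=qkf(u)-q^2|\nabla\theta|^2$, and (5) gives
$$q^5|\nabla\theta|^2\,w_P=(1-b)q^3k+u\det D^2u. \tag{7}$$
In $D$ the right side equals $u\det\big(D^2u-(1-b)\nabla u\otimes\nabla u/u\big)$, which is positive by (T1) if $D$ is convex. In $\{u\le0\}$ it is at least $(1-b)q^3k$, with equality on $\{u=0\}$.

### The Airy field

Put
$$T(s,\xi)=\big(\tfrac12|\xi|^2+F(s)\big)\mathrm{Id}-\xi\otimes\xi.$$
For every solution the rows of $T(u,\nabla u)$ are curl free. So there is a $C^1$ map $G:\Omega\to\mathbb R^2$, unique up to a constant, with $DG=T(u,\nabla u)$.

An *oval* is a bounded convex domain with $C^\infty$ boundary of positive curvature. We parametrize its boundary by $\theta$ and denote $d/d\theta$ along it by a prime. A solution on an oval is smooth near $\partial\Omega$ and has $q>0$ there. Its *flux density* is
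$$m(\theta)=P/k=q^2/(2k)\quad\text{on }\partial\Omega.$$
Along $\partial\Omega$ we have $G'=m\tau$. Thus $m$ is *centred*, meaning $\int mn\,d\theta=0$, and $G(\partial\Omega)$ bounds a convex body $K$. The support function of $K$ is $H=G\cdot n$, and $H''+H=m$. Since $\operatorname{div}G=2F(u)$,
$$2\int_\Omega F(u)=\int_{\partial\Omega}H\,d\ell=\int hm\,d\theta. \tag{8}$$

### Convex solutions

A solution is *convex* if $\Omega$ is an oval, $u$ has a single critical point $o$, $D^2u(o)<0$, and $k>0$ on $\overline\Omega\setminus\{o\}$. Write $M=u(o)$ and $P^*=F(M)$.

For a convex solution, $\theta$ and $s=u$ are global coordinates on $\overline\Omega\setminus\{o\}$. The function $h(\theta,s)$ is the support function of $\{u\ge s\}$, and $\partial_sh=-1/q$. By (5), $P$ increases with $s$ at fixed $\theta$. So $(\theta,P)$ maps $\overline\Omega\setminus\{o\}$ diffeomorphically onto
$$\Sigma=\{P_\partial(\theta)\le P<P^*\},$$
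where $P_\partial>0$ is the boundary value of $P$. By (7), $w_P>0$ on $\Sigma$.

**Lemma 1.** *A solution that is a limit of convex solutions satisfies part 2 of the Theorem. In particular, it is convex if its domain is an oval.*

*Proof.* For a convex solution, $q$ increases with $s\in[-\kappa,0]$ and $\int ds/q\le\operatorname{diam}\Omega$. Hence
$$\sqrt{2P}\ge\frac{\min(u,0)+\kappa}{\operatorname{diam}\Omega}.$$
The limit therefore has $\nabla u\ne0$ in $\Omega\cap\{u\le0\}$. Its superlevel sets are convex, so $k\ge0$.

In $D$ the claim follows from (T1). In $\{u<0\}$, the function $k/q=\frac12\operatorname{Re}(\partial^2u/(\partial u)^2)$ is harmonic, where $\partial$ is the complex derivative. It is not identically zero, since the level curves are closed. So it is positive.

Let $x_0\in\partial D$. If $\nabla\theta(x_0)=0$, then (T2) applied to $\theta-\theta(x_0)$ shows that $k$ changes sign, which is impossible. If $k(x_0)=0$, then $w_P(x_0)=0$ by (7). Subtracting a translation and applying (T2), we find that $w_P$ changes sign or vanishes identically near $x_0$. But $w_P>0$ off $\partial D$. ∎

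## 3. The basic inequality

**Lemma 2.** *Let $C=S^1\times(0,P_1)$, and let $a$ be measurable and bounded between positive constants. Suppose $\sigma\in W^{2,\infty}(C)$ satisfies $\inf\sigma>0$ and $a\sigma_{PP}+\sigma_{\theta\theta}+\sigma\le0$. Then*
$$\iint_C(a\zeta_P^2+\zeta_\theta^2-\zeta^2)\ge0\qquad\text{for all }\zeta\in H^1(C)\text{ with }\iint_C\zeta=0.$$

*Proof.* Split $\zeta$ into its $P$-average and the remainder. The form splits accordingly, and Wirtinger's inequality handles the average.

Let $\Lambda$ be the minimum of $\iint(a\zeta_P^2+\zeta_\theta^2)/\iint\zeta^2$ over functions with zero $P$-average, and let $\zeta$ attain it. The Euler–Lagrange equation holds trivially for test functions independent of $P$, so it holds for all test functions in $H^1(C)$.

The function $d=\int_0^P\zeta$ vanishes on $\partial C$. Testing with $P$-primitives of functions in $C_c^\infty(C)$ gives
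$$ad_{PP}+d_{\theta\theta}+\Lambda d=0,$$
and so $d\in W^{2,2}(C)$. If $\Lambda\le1$, then $d/\sigma$ solves a uniformly elliptic equation with bounded coefficients and nonpositive zeroth-order coefficient. The maximum principle for strong solutions [11, Theorem 9.6] gives $d=0$, a contradiction. ∎

For the rest of this section fix a convex solution with $o=0$. Let $\mathcal H$ be the space of $\varphi\in H^1(\Omega)$ whose trace lies in $H^1(\partial\Omega)$. On $\mathcal H$ define
$$\mathcal B(\varphi)=Q(\varphi)+\int_{\partial\Omega}P(\zeta'^2+\zeta^2)\,d\theta.$$
For $\varphi$ regular near $\partial\Omega$, Green's formula and $\partial_nq=-kq$ give
$$\mathcal B(\varphi,\chi)=\int_\Omega\chi L\varphi-\int_{\partial\Omega}\frac\chi q\,\mathcal N\varphi\,d\theta,\qquad \mathcal N\varphi=(P\zeta')'+P\zeta-2m\,\partial_n\zeta. \tag{9}$$

The operator $\mathcal N$ is the linearized flux density. Indeed, vary $(\Omega,u)$ keeping $u=-\kappa$ on the boundary, with $\dot u=\varphi$. Then $\dot h=\zeta$, the boundary point with normal $n$ has velocity $\zeta n+\zeta'\tau$, and $\dot q=-q\,\partial_n\zeta+kq'\zeta'$. From $m=P(h''+h)$ we get $\dot m=\mathcal N\varphi$.

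In particular, translations lie in the kernel of $\mathcal B$. The variation $u(\lambda x)$ gives $\mathcal Nz=m$, so (8) and (9) yield
$$\mathcal B(z)=-4\int F(u)+\int hm\,d\theta=-2\int F(u)<0. \tag{10}$$

Extend $\zeta$ from $\Sigma$ to $S^1\times(0,P^*)$ by making it independent of $P$ on $\{P<P_\partial\}$. If $\varphi$ vanishes near $0$, the identity $Lq=-q|\nabla\theta|^2$ gives
$$Q(\varphi)=\int_\Omega q^2\big(|\nabla\zeta|^2-|\nabla\theta|^2\zeta^2\big)-2\int_{\partial\Omega}P\zeta^2d\theta.$$
Changing variables, we obtain
$$\mathcal B(\varphi)=\int_0^{P^*}\!\!\int_{S^1}\big(q^4\zeta_P^2+\zeta_\theta^2-\zeta^2\big)\,d\theta\,dP, \tag{11}$$
where the first term is zero outside $\Sigma$. The functional $\mu(\varphi)=\iint\zeta\,d\theta\,dP$ is bounded on $\mathcal H$, because $q|\nabla\theta|^2\le C/|x|$.

**Proposition 3.** *Let $r_K$ be the inradius of $K$ and put $\varepsilon=r_K/(P^*)^2$. If $\varphi\in\mathcal H$ and $\mu(\varphi)=0$, then*
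$$\mathcal B(\varphi)\ge\mathcal R(\varphi):=\iint_\Sigma\frac{2\varepsilon q^4}{2\varepsilon+w_P}\,\zeta_P^2\,d\theta\,dP.$$

*Proof.* Normalize $G(0)=0$ and define on $\Sigma$
$$\sigma=(2-b)\,G\cdot n-bhP-uq.$$
We have $(G\cdot n)_P=(P-q^2)h_P$. Using (5) and $uf(u)=(p+1)F(u)$, the terms of $\sigma_P$ containing $u_P$ cancel, and $\sigma_P=-w$.

By (6), the distribution $q^4\sigma_{PP}+\sigma_{\theta\theta}+\sigma$ is independent of $P$. As $P\to P^*$, both $\sigma$ and $q^4w_P$ tend uniformly to zero; for the latter use (7) and $|\nabla\theta|\ge k\ge c/q$ near $0$. Hence
$$q^4\sigma_{PP}+\sigma_{\theta\theta}+\sigma=0,\qquad \sigma_{PP}=-w_P<0\qquad\text{in }\Sigma. \tag{12}$$
On $\partial\Omega$ we have $\sigma-P\sigma_P=(2-b)H+\kappa q/2$.

Let $c_K$ be the centre of a largest disc in $K$. Subtract $(2-b)(1-P/P^*)\,c_K\cdot n$ from $\sigma$. This preserves (12) and the limit at $P^*$, and now $\sigma-P\sigma_P>r_K$ on $\partial\Omega$.

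Extend $\sigma$ to $\{P<P_\partial\}$ by its tangent lines in $P$. The extension is $C^{1,1}$ away from $P=P^*$ and concave in $P$. It exceeds $r_K$ at $P=0$. Therefore $\sigma>r_K(1-P/P^*)$, and
$$\hat\sigma=\sigma-\varepsilon(P^*-P)^2>0\qquad\text{for }0\le P<P^*.$$
Let $a=q^4w_P/(2\varepsilon+w_P)$ on $\Sigma$, and let $a$ be a large constant on $\{P<P_\partial\}$. Then $a\hat\sigma_{PP}+\hat\sigma_{\theta\theta}+\hat\sigma\le0$.

Lemma 2, with $P_1$ close to $P^*$, and (11) prove the inequality when $\varphi$ vanishes near $0$. Such functions are dense in $\ker\mu$, since a point has zero capacity. The general case follows by lower semicontinuity of $\mathcal R$. ∎

**Corollary 4.**

1. *Every two-dimensional subspace of $\mathcal H$ on which $\mathcal B\le0$ contains a nonzero translation.*
2. *The kernel of $\mathcal B$ consists of the translations.*
3. *If $\varphi\in H_0^1(\Omega)$ and $\int f(u)\varphi=0$, then $Q(\varphi)\ge2\alpha^2\int F(u)+\mathcal R(\varphi+\alpha z)$ for some $\alpha\in\mathbb R$.*

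*Proof.* A subspace as in 1 contains some $\varphi\ne0$ with $\mu(\varphi)=0$. By Proposition 3, $\zeta$ depends only on $\theta$. Since $\zeta$ is bounded, (11) extends to it by a cutoff. Thus $\int(\zeta'^2-\zeta^2)\le0$ and $\int\zeta=0$, so $\varphi$ is a translation.

For 2, apply 1 to the span of $z$ and a kernel element, and use (10).

For 3, note that $\mathcal B(z,\varphi)=0$ by (9), and that $\mu(z)\ne0$ by (10) and Proposition 3. Choose $\alpha$ with $\mu(\varphi+\alpha z)=0$. ∎

## 4. Comparison solutions

### A chart

Let $u_0$ be a solution with $\nabla u_0\ne0$ on $\{u_0=0\}$. Choose a smooth vector field $X$ and a smooth function $\chi$ such that $\chi=0$ near $\{u_0=0\}$ and $\omega:=\chi-X\cdot\nabla u_0>0$. Fix $r>2$. For small $v\in W^{2,r}$ put
$$u_v=(u_0+\chi v)\circ(\mathrm{id}+vX)^{-1}.$$
This chart has two properties.

**(C1)** The map $v\mapsto(\Delta u_v+f(u_v))\circ(\mathrm{id}+vX)$ is smooth from $W^{2,r}$ to $L^r$, because $v$ enters $f(u_0+\chi v)$ only where $f$ is smooth. Its derivative at $0$ is $-L(\omega v)$. This equals $\omega\Delta v$ plus lower-order terms with bounded coefficients, since $L\omega\in L^\infty$.

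**(C2)** If solutions $u_j$ converge to $u_0$, then $u_j=u_{v_j}$ with $v_j\to0$ in $W^{2,r}$. Indeed, $\omega>0$ lets us solve $u_j(x+vX)=u_0+\chi v$ pointwise for $v$. The Hessians $D^2u_j$ are bounded and converge locally uniformly off $\{u_0=0\}$, so dominated convergence applies. This holds on interior subdomains, and up to the boundary for smoothly converging ovals.

In the rest of this section $\kappa$ is fixed, and convex solutions are normalized by $o=0$.

**Lemma 5.** *Let $m_t$ be a smooth finite-dimensional family of smooth, positive, centred functions. Let $(\Omega_0,u_0)$ be a convex solution with flux density $m_0$. For $t$ near $0$ there is a locally unique convex solution $(\Omega_t,u_t)$ with flux density $m_t$, and $u_t(x)$ is $C^1$ in $(t,x)$.*

*Proof.* Use the chart on $\Omega_0$, with $\chi=0$ also near $\partial\Omega_0$. Take $v\in W^{2,r}(\Omega_0)$ with trace in $W^{2,r}(\partial\Omega_0)$, and an extra unknown $c\in\mathbb R^2$. Impose the differential equation, the normalization $\nabla u_v(0)=0$, and the boundary condition
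$$k\,(m_t(\theta)+c\cdot n)=P\qquad\text{in }L^r.$$
Up to nonvanishing factors and compact terms, the linearization consists of the Laplacians of $\Omega_0$ and of $\partial\Omega_0$. It is therefore Fredholm of index zero.

A kernel element gives $\varphi=\omega v$ with $L\varphi=0$, $\mathcal N\varphi=c\cdot n$ and $\nabla\varphi(0)=0$. Testing (9) with translations gives $c=0$. Corollary 4 and $D^2u_0(0)<0$ then give $\varphi=0$.

The implicit function theorem applies. Bootstrapping the boundary condition shows that $\Omega_t$ is an oval, with locally uniform bounds. Since flux densities are centred, $c=0$. Convexity persists because $u_t\to u_0$ in $C^2$ near $0$ and the angles $\theta$ converge in $C^1$ elsewhere. Local uniqueness follows from (C2). ∎

For a one-parameter family, $\varphi=\partial_tu_t$ satisfies $L\varphi=0$ and $\mathcal N\varphi=\dot m$. By elliptic estimates, $\varphi$ is Lipschitz, and smooth off the free boundary up to $\partial\Omega_t$. The functions $\theta$ and $\zeta$ are $C^{1,\alpha}$ away from $0$. All these bounds are locally uniform in $t$.

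Let $q_t(\theta,s)$ denote $|\nabla u_t|$ at the point of $\{u_t=s\}$ with normal $n(\theta)$.

**Lemma 6.** *If $\dot m>0$, then $\partial_tM_t>0$ and $\partial_tq_t(\theta,s)>0$ for $-\kappa\le s<M_t$.*

*Proof.* We have $\partial_tM_t=\varphi(0)$. From $\partial_sh=-1/q$ and $\partial_th=\zeta$ we get $\partial_tq_t=q^2\zeta_P/u_P$. So we must prove that $\varphi(0)>0$ and $\zeta_P>0$. In doing so we may subtract any translation from $\varphi$.

Call a relatively open set $N\subset\overline\Omega$ *marked* if it is a component of $\{\varphi>0\}$, or a component of $\{\varphi<0\}$ disjoint from $\partial\Omega$. By (9), a marked set has $\mathcal B(\varphi1_N)=\mathcal B(\varphi,\varphi1_N)\le0$, with strict inequality if it meets $\partial\Omega$.

*There is at most one marked set.* Otherwise Corollary 4 gives a nonzero translation $\alpha_1\varphi1_{N_1}+\alpha_2\varphi1_{N_2}$. It does not vanish identically on $\partial\Omega$, so $\mathcal B$ is negative on it. But $\mathcal B$ vanishes on translations.

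Suppose that $\varphi(0)=0$, or that $\zeta_P$ vanishes at an interior point. After subtracting a translation, $\varphi$ has an interior critical zero. By (T2), at least four sectors of alternating sign meet there. Since $\{\varphi>0\}$ is connected, two positive sectors can be joined inside it. The resulting Jordan curve encloses a negative component, which is a second marked set. Hence $\varphi(0)\ne0$, and $\zeta_P$ has a fixed strict sign in $\Omega\setminus\{0\}$.

At a point $x_0\in\partial\Omega$, subtract a translation so that $\zeta=\zeta'=0$ there. Then
$$P\zeta''=\dot m+2m\,\partial_n\zeta\qquad\text{at }x_0, \tag{13}$$
and $\partial_n\zeta$ is a negative multiple of $\zeta_P$, by (4).

If $\zeta_P(x_0)=0$, then $\nabla\zeta(x_0)=0$ and $\zeta''>0$. Also $\Delta\zeta(x_0)=0$ by (6). Thus $\varphi$ is positive along $\partial\Omega$ on both sides of $x_0$ and negative along the inner normal. The same Jordan curve argument gives a contradiction.

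Finally, suppose $\zeta_P<0$ everywhere. Then $\varphi(0)<0$, since otherwise $\zeta\to+\infty$ at $0$. By (13), $\zeta''+\zeta>0$ on $\partial\Omega$, so $\zeta|_{\partial\Omega}$ is the support function of a convex body. After subtracting a translation, $\varphi>0$ on $\partial\Omega$ while $\varphi(0)<0$. Again there are two marked sets. ∎

### The global family

The radial solutions are $M\Upsilon(M^{-b}|x|)$, where $\Upsilon$ is the radial profile with $\Upsilon(0)=1$. Beyond its zero $r_0$, this profile is $-c_0\log(r/r_0)$ with $c_0>0$. The mass, the radius of the domain and the flux density are
$$I=2\pi c_0M,\qquad R=r_0M^be^{\kappa/(c_0M)},\qquad m=\frac{c_0^2M^2}{2R}. \tag{14}$$
Thus $m$ increases from $0$ to $\infty$ with $M$. For each fixed $s$, the gradient on $\{u=s\}$ tends to infinity with $M$.

**Proposition 7.** *Let $m$ be smooth, positive and centred. There is a $C^1$ family of convex solutions $(\Omega_t,u_t)$, $t>0$, with flux densities $tm$. As $t\to0$, $M_t\to0$. As $t\to\infty$, both $M_t$ and $q_t(\theta,s)$ tend to infinity.*

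*Proof.* We first show that a convex solution can be continued along any segment of smooth centred densities with $\dot m>0$. Openness is Lemma 5.

By Lemma 6, $q$ stays bounded below on the boundary. So $k=P/m$ is bounded below, and the diameter and $I=\int2m/q\,d\theta$ are bounded. By Section 2, $q$ and hence $k$ are bounded above, and $u$ is harmonic in a boundary strip of fixed width. Bootstrapping $k=P/m(\theta)$ bounds the boundary in every $C^l$ norm. Limits are solutions on ovals, and they are convex by Lemma 1. This proves closedness.

Choose constants $0<m_-<m<m_+$. Define $u_t$ by continuing the radial solution with density $tm_-$ along the segment to $tm$. By Lemma 5, the result is $C^1$ in $t$.

Continue further from $tm$ to $tm_+$. The resulting broken path can be deformed into a path of constants, through increasing broken paths with the same endpoints. Continuation is possible along each of them, so by local uniqueness the final solution does not change. It is therefore radial.

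By Lemma 6, $M_t$ and $q_t$ lie between their values for the radial solutions with densities $tm_-$ and $tm_+$. The limits follow from (14). ∎

Choose $H>0$ with $H''+H=m$, and put $g=Hn+H'\tau$. Normalize the Airy field $G_t$ of $u_t$ so that $G_t=tg$ on $\partial\Omega_t$. Let $\mathcal J=[-\kappa,\infty)\times\mathbb R^2$ and $\mathcal Z=[-\kappa,0]\times\{0\}$.

**Proposition 8.** *The formulas*
$$\Gamma\big(u_t(y),\nabla u_t(y)\big)=G_t(y),\qquad \Gamma|_{\mathcal Z}=0$$
*define a continuous map $\Gamma:\mathcal J\to\mathbb R^2$, locally Lipschitz off $\mathcal Z$. On $\{s\ne0,\ \xi\ne0\}$ it is $C^1$, $\det D_\xi\Gamma>0$, and*
$$T(s,\xi)=\partial_s\Gamma\otimes\xi+(D_\xi\Gamma)B, \tag{15}$$
*where $B(s,\xi)$ is symmetric with trace $-f(s)$. For $s<0$, the map $\Gamma(s,\cdot)$ is injective on $\xi\ne0$.*

*Proof.* By Lemma 6, Proposition 7 and the bound $q_t^2\le2F(M_t)-2F(s)$, the function $q_t(\theta,s)$ increases strictly from $0$ to $\infty$ on the interval where $M_t>s$. So
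$$(t,y)\mapsto(u_t(y),\nabla u_t(y))$$
is a bijection onto $\mathcal J\setminus\mathcal Z$.

This map is locally bi-Lipschitz, and a $C^1$ diffeomorphism off $s=0$. For $y\ne0$ this holds because $\partial_tq_t$ is continuous and positive. At $y=0$ it holds because the Jacobian is $\partial_tM_t\det D^2u_t(0)\ne0$. Differentiating the definition of $\Gamma$ in $y$ gives (15) with $B=D^2u_t(y)$.

Along a level curve, $dG_t=P\tau\,d\ell$. So $G_t$ maps $\{u_t=s\}$ bijectively onto a convex curve with outer normal $n(\theta)$. Its support function is $G_t\cdot n$, and $\partial_s(G_t\cdot n)=-(P-q^2)/q$. Hence this support function is
$$H_t(\theta,s)=tH(\theta)+\int_{-\kappa}^s\Big(\frac{q_t}2-\frac{F}{q_t}\Big)ds'. \tag{16}$$
Lemma 6 gives $\partial_tH_t>0$, so for fixed $s$ these curves are strictly nested. This proves injectivity. It also shows that $(t,\theta)\mapsto G_t$ has positive Jacobian. So does $(t,\theta)\mapsto-q_tn$, and therefore $\det D_\xi\Gamma>0$.

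For $t\ge t_0$ we have $P\ge\frac12\min q_{t_0}(\cdot,-\kappa)^2$. Thus $t\to0$ as $(s,\xi)\to\mathcal Z$. By (16),
$$|G_t|\le t\max H+(\kappa+M_t)\sqrt{F(M_t)}\to0\qquad(t\to0),$$
which proves continuity at $\mathcal Z$. ∎

## 5. Every solution is a limit of convex solutions

The idea is easiest to see for an arbitrary solution $u$ on an oval. Build $\Gamma$ from the flux density of $u$, and put $e=G-\Gamma(u,\nabla u)$. By (15),
$$De=(D_\xi\Gamma)(B-D^2u),\qquad\text{so}\qquad \det De\le0, \tag{17}$$
because $B-D^2u$ is symmetric and trace free. On the boundary, $e=(1-t(\theta))g(\theta)$. This curve encloses the signed area $\frac12\int(1-t)^2Hm\,d\theta\ge0$. Hence $t\equiv1$, and $u$ has the same Cauchy data as a convex solution.

For general domains we need an approximate version of this argument, together with the following estimates.

**Lemma 9.** *Fix $\kappa$ and suppose $c_1\le H\le C_1$ with $c_1>0$. For $\frac12\le t\le2$, the height $M_t$ and the perimeter of $\Omega_t$ are bounded. Moreover, for $0<\delta\le\frac12$,*
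$$\int\Big(\frac1{q_{1-\delta}(\theta,-\kappa)}-\frac1{q_{1+\delta}(\theta,-\kappa)}\Big)m\,d\theta\le C\delta. \tag{18}$$
*All constants depend only on $p,\kappa,c_1,C_1$.*

*Proof.* By (16) and $q\le\sqrt2\,M^{1-b}$,
$$\int_{\partial D}P\,d\ell=\int H_t(\theta,0)\,d\theta\le C(1+M^{1-b}).$$
We claim that the left side is at least $cM^{2-b}$. This bounds $M$.

By scaling, it suffices to prove the claim for $M=1$. Then $u\ge\frac12$ on the disc of radius $\frac13$ about $0$. Also $-\Delta u\ge u$ in $D$, so $\lambda_1(D)\ge1$. Hence $D$ lies in a half-plane whose edge is within distance $3$ of $0$.

Comparison with the Green function of $D$ gives $q\ge c\varpi$ on $\partial D$. Comparison with the half-plane shows that the part of $\partial D$ in a fixed large disc has harmonic measure at least $\frac12$. This part has bounded length, so the claim follows from Cauchy–Schwarz.

Let $\ell$ be the perimeter of $\Omega_t$. By (8) and Cauchy–Schwarz,
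$$c\ell\le\int F(u_t)\le M_tI_t\le CI_t=C\int_{\partial\Omega_t}q\,d\ell\le C\ell^{1/2}.$$
This bounds $\ell$, $I_t$ and $\int F(u_t)$.

Now put
$$E(t)=\int\big(F(u_t)-\tfrac12|\nabla u_t|^2\big)=b\int F(u_t)-\frac{\kappa I_t}2.$$
Hadamard's formula gives $\dot E=\int tm\dot h\,d\theta$. By (8), the function $J=2\int F(u_t)-E$ therefore has $\dot J=\int mh\,d\theta>0$. Using (8) again, with $d\ell=2tm\,q_t^{-2}d\theta$, we can write
$$J(t)=\int\Big(\frac{(2-b)t^2H}{q_t^2}+\frac{\kappa t}{q_t}\Big)m\,d\theta,\qquad q_t=q_t(\theta,-\kappa).$$
For $t_1<t_2$, the inequalities $J(t_1)\le J(t_2)$ and $q_{t_1}\le q_{t_2}$ give
$$\kappa t_1\int\big(q_{t_1}^{-1}-q_{t_2}^{-1}\big)m\,d\theta\le(1-t_1^2/t_2^2)\,J(t_2).$$
Since $J$ is bounded, (18) follows. ∎

**Proposition 10.** *Every solution $(\Omega,u)$ is a limit of convex solutions with the same $\kappa$ and with $r_K$ bounded below.*

*Proof.* **Step 1: approximation near the boundary.** Take ovals $\Omega_j\supset\Omega$ converging to $\Omega$. For bounded $\rho$ with compact support in $\Omega$, set
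$$\Pi(\rho)=\int\rho\nabla R_\Omega\rho,$$
and define $\Pi_j$ likewise for $\Omega_j$. The Rellich identity gives
$$\Pi_j(\rho)=-\frac12\int_{\partial\Omega_j}|\nabla R_{\Omega_j}\rho|^2\,n\,d\ell.$$
We have $\Pi(f(u))=\int\nabla F(u)=0$. The derivative of $\Pi$ at $f(u)$ is
$$\rho\mapsto\int\rho\,\big(\nabla u-R_\Omega\nabla f(u)\big).$$
Since $R_\Omega\nabla f(u)\to0$ at $\partial\Omega$, (3) shows that this derivative maps $C_c^\infty(\Omega)$ onto $\mathbb R^2$. By the implicit function theorem there are $\rho_j\to0$, in a fixed two-dimensional subspace of $C_c^\infty(\Omega)$, with $\Pi_j(f(u)+\rho_j)=0$. Put
$$U_j=-\kappa+R_{\Omega_j}(f(u)+\rho_j).$$
Then $U_j\to u$ uniformly.

Choose a thin annulus $A\Subset\Omega$ surrounding $\{u\ge0\}$ and the supports of the $\rho_j$, such that $\nabla u\ne0$ and $\det D^2u\ne0$ on $\overline A$. This is possible because $u$ is harmonic and not affine near $\partial\Omega$. In $A$ and outside it, $U_j$ is harmonic and $-\kappa<U_j<0$ for large $j$.

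Let $\beta_j(\theta)$ be $|\nabla U_j|$ on $\partial\Omega_j$, and let $m_j=\beta_j^2/(2k)$. The function $m_j$ is centred. So $U_j$ has a single-valued Airy field $\mathsf G_j$ in $A$ and outside it, and we may take $\mathsf G_j\to G$ smoothly near $\overline A$.

Comparison with the Green function and with barriers gives $c\varpi\le\beta_j\le C$. By (T3), the body bounded by $\mathsf G_j(\partial\Omega_j)$ then has widths
$$\tfrac14\int\beta_j^2|\tau\cdot\nu|\,d\ell\qquad(|\nu|=1)$$
bounded above and below. Pass to a subsequence and add a common constant to $G$ and $\mathsf G_j$. Then $H^{(j)}=\mathsf G_j\cdot n$ lies between fixed positive constants on $\partial\Omega_j$.

Let $u_t$, $q_t$, $g$ and $\Gamma$ be the objects of Section 4 built from $m_j$ and $H^{(j)}$. They depend on $j$. Define $t_j(\theta)$ by
$$q_{t_j(\theta)}(\theta,-\kappa)=\beta_j(\theta).$$

**Step 2: gluing.** Since $\det D^2u\neq0$ on $\overline A$, there is a diffeomorphism $\Phi_j$ of $\Omega_j$ with $\nabla U_j\circ\Phi_j=\nabla u$ near $\overline A$. We may take it to be the identity near the boundary and to converge smoothly to the identity.

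Use the polar coordinates $(\theta,q)$ of $-\nabla u$ as local coordinates on $A$. There $n\cdot dG=\frac q2\,du$. So the function $\Lambda=G\cdot n-qu/2$ satisfies
$$u=-2\Lambda_q,\qquad G=(\Lambda-q\Lambda_q)n+\Lambda_\theta\tau. \tag{19}$$
In the same way, $(U_j,\mathsf G_j)\circ\Phi_j$ comes from a function $\Lambda_j$, and $\Lambda_j\to\Lambda$. Choose positive $\epsilon_j\to0$ with $\|\Lambda_j-\Lambda\|_{C^2(A)}\le\epsilon_j$.

Let $\eta$ be smooth, equal to $0$ near the inner boundary of $A$ and to $1$ near the outer boundary. Let $\gamma$ be the fourth power of a function in $C_c^\infty(A)$ that equals $1$ on a neighbourhood of the closure of $\{\eta\neq0,1\}$. For $\lambda\in\mathbb R^2$ with $|\lambda|\le1$, put
$$\tilde\Lambda=\Lambda+\eta(\Lambda_j-\Lambda)+\epsilon_j\gamma\,(\lambda_1+\lambda_2q).$$
Define $\tilde u$ and $\tilde G$ from $\tilde\Lambda$ by (19). Then $n\cdot d\tilde G=\frac q2\,d\tilde u$, and $-\kappa<\tilde u<0$ for large $j$.

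Define a continuous map $e:\overline\Omega_j\to\mathbb R^2$ by
$$e=\begin{cases}G-\Gamma(u,\nabla u)&\text{in the region enclosed by }A,\\ \tilde G-\Gamma(\tilde u,\nabla u)&\text{in }A,\\ \big(\mathsf G_j-\Gamma(U_j,\nabla U_j)\big)\circ\Phi_j&\text{outside }A.\end{cases}$$
By (17), $\det De\le0$ a.e. off $A$.

In $A$, put $N=T(u,\nabla u)^{-1}D\tilde G$, which is close to the identity matrix. Then $\nabla\tilde u=N^{\mathsf T}\nabla u$, and (15) gives
$$De=(D_\xi\Gamma)\,(B-D^2u\,N^{-1})\,N.$$
The matrix $D^2u\,N^{-1}$ depends smoothly on the 2-jet of $\tilde\Lambda$. If $\tilde\Lambda$ is replaced by $\Lambda$ or $\Lambda_j$, it becomes the Hessian of a harmonic function. Since $\gamma+|D\gamma|+|D^2\gamma|\le C\sqrt\gamma$, the matrix $B-D^2u\,N^{-1}$ lies within $C\epsilon_j\sqrt\gamma$ of the symmetric trace-free matrices. A matrix at distance $d$ from that subspace has determinant at most $d^2/2$. Hence
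$$\det De\le C\epsilon_j^2\,\gamma\,\det D_\xi\Gamma(\tilde u,\nabla u)\qquad\text{in }A, \tag{20}$$
with $C$ independent of $j$ and $\lambda$.

We now average over $\lambda$, which avoids any need for pointwise bounds on $\Gamma$. Fix $R\ge1+\sup|\tilde G|$, uniformly in $j$ and $\lambda$, and let
$$W=1_{\{|\Gamma|\le R\}}\det D_\xi\Gamma.$$
By the injectivity in Proposition 8, $\int W(s,\xi)\,d\xi\le\pi R^2$ for each $s<0$.

For fixed $x$, the function $\tilde u$ is affine in $\lambda$. Its gradient is $-2\epsilon_j(\gamma_q,\ \gamma+q\gamma_q)$, which has length at least $c\epsilon_j\gamma$. So (20) gives
$$\int_{|\lambda|\le1}\int_{A\cap\{|e|\le1\}}(\det De)_+\,dx\,d\lambda\le C\epsilon_j\int_{-\kappa}^0\int_AW(s,\nabla u(x))\,dx\,ds\le C\epsilon_j.$$
The last inequality holds because $\nabla u$ is a local diffeomorphism near the compact set $\overline A$. Fix $\lambda$ such that
$$\int_{A\cap\{|e|\le1\}}(\det De)_+\,dx\le C\epsilon_j. \tag{21}$$

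**Step 3: degree.** Let $Z$ be the compact set on which the argument of $\Gamma$ lies in $\mathcal Z$. It contains all singular points of the free boundary. On $Z$, the map $e$ agrees with $G$ or $\mathsf G_j\circ\Phi_j$. These are $C^1$ maps whose differentials vanish on $Z$, so $e(Z)$ is a null set.

Off $Z$, the map $e$ is locally Lipschitz, and it is $C^1$ outside a relatively closed null set. Hence almost every $y$ is a regular value all of whose preimages are points near which $e$ is $C^1$. For such $y$, the degree $\deg(e,\Omega_j,y)$ is at most the number of preimages in $A$ with $\det De>0$. The area formula and (21) give
$$\int_{|y|<1}\deg(e,\Omega_j,y)\,dy\le C\epsilon_j.$$
By Stokes' theorem, the left side equals
$$\frac12\oint_{\partial\Omega_j}\min(1,|e|^{-2})\,(e_1de_2-e_2de_1).$$
On $\partial\Omega_j$ we have $e=(1-t_j)g$, so $e_1de_2-e_2de_1=(1-t_j)^2H^{(j)}m_j\,d\theta$. Therefore
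$$\int\min\{(1-t_j)^2,1\}\,m_j\,d\theta\to0. \tag{22}$$

**Step 4: identification of the limit.** Let $(\bar\Omega_j,\bar u_j)$ denote the comparison solution with $t=1$, and let $\bar\beta_j(\theta)$ be its boundary gradient. By (22), (18) and Lemma 6, for each $\delta>0$ the set
$$\{|\beta_j^{-1}-\bar\beta_j^{-1}|>\delta\}$$
has $m_jd\theta$-measure tending to zero.

By Lemma 9, the functions $\bar u_j$ are uniformly Lipschitz and their domains are uniformly bounded. Since $\bar u_j(0)>0$, we have $\bar u_j+\kappa\ge\kappa/2$ on a fixed disc. Hence $\bar\beta_j\ge c\varpi$.

The arclength elements of the two boundaries are $2m_j\beta_j^{-2}d\theta$ and $2m_j\bar\beta_j^{-2}d\theta$. So (T3) says that $\beta_j^{-2}$ and $\bar\beta_j^{-2}$ are uniformly integrable with respect to $m_jd\theta$. It follows that
$$\int\big(|\beta_j^{-2}-\bar\beta_j^{-2}|+|\beta_j^{-1}-\bar\beta_j^{-1}|\big)\,m_j\,d\theta\to0.$$
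The first term shows that, after a translation, the two boundaries parametrized by $\theta$ are uniformly close. The second shows that the measures $\beta_jd\ell$ and $\bar\beta_jd\ell$ have the same weak limits.

A subsequence of $\bar u_j$ thus converges to a solution $\bar u$ on $\Omega$. The two measures are the distributional Laplacians of the extended functions near the boundary. So $u-\bar u$ is harmonic across $\partial\Omega$. It vanishes outside $\Omega$, and hence near $\partial\Omega$.

By Lemma 1, the set $\Omega\cap\{\bar u<0\}$ is connected, and analytic continuation gives $u=\bar u$ on its closure. In the convex set $\{\bar u>0\}$, both functions are positive solutions of $-\Delta v=v^p$ with zero boundary values and the same flux. So they coincide there too. ∎

Proposition 10 and Lemma 1 prove part 2 of the Theorem. In particular, every solution has $\nabla u\ne0$ on its free boundary.

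## 6. Nondegeneracy and uniqueness

**Proposition 11.** *Let $(\Omega,u)$ be any solution. If $\eta\in H_0^1(\Omega)\oplus\mathbb R$ satisfies $L\eta=0$ and $\int V\eta=0$, then $\eta=0$.*

*Proof.* Fix a disc $O\Subset\Omega\cap\{u<0\}$, and put
$$Y=\Big\{\varphi\in H_0^1(\Omega):\int f(u)\varphi=0\Big\}.$$
We first show that
$$Q(\varphi)\ge c\int_O(\varphi/q)_P^2\,dx\qquad\text{for all }\varphi\in Y. \tag{23}$$
For the convex solutions $\bar u_j\to u$ of Proposition 10, this follows from Corollary 4(3), with $c>0$ independent of $j$. Indeed, $r_K$ and $\int F(\bar u_j)$ are bounded below, $P^*$ is bounded, and $\bar u_j\to u$ smoothly on $\overline O$, where $q,k>0$.

The identity $V\nabla u=\nabla f(u)$ and $C^1$ convergence show that the corresponding measures $V$ converge weakly. We can therefore pass to the limit for $\varphi\in Y\cap C_c^\infty(\Omega)$, after correcting the constraint by a vanishing multiple of a fixed test function. Density gives (23).

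The function $u$ is $Q$-orthogonal to $Y$, and
$$Q(u)=(1-p)\int uf(u)+\kappa I>0.$$
So $Q\ge0$ on the hyperplane $Y\oplus\mathbb Ru$ of $H_0^1\oplus\mathbb R$. On the other hand, $Q(1)=-\int V<0$.

The hypotheses say that $\eta$ lies in the kernel of $Q$ on $H_0^1\oplus\mathbb R$. Choose a constant $\alpha$ with $\eta+\alpha\in Y\oplus\mathbb Ru$. Then $0\le Q(\eta+\alpha)=\alpha^2Q(1)$, so $\alpha=0$. Since $Q(\eta)=0$ and $Q(u)>0$, it follows that $\eta\in Y$.

By (23), $\eta/q$ locally depends only on $\theta$ in $O$. By (6), $\eta$ agrees with a translation on an open set, and hence everywhere by unique continuation. Finally, $\eta\in H^1_0(\Omega)$ is harmonic near $\partial\Omega$, so it tends to zero there. Thus (3) gives $\eta=0$. ∎

**Proof of part 1 of the Theorem.**

*Necessity of (2).* If $p=1$, then $\lambda_1(\Omega)<\lambda_1(D)=1$. If $p<1$, let $\alpha>0$ be the maximum of $u/v_\Omega$, which is attained in $D$. At a maximum point, $0\le\Delta(\alpha v_\Omega-u)=(\alpha^p-\alpha)v_\Omega^p$. Hence $\alpha\le1$, and $I<\int v_\Omega^p$.

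*Compactness.* Assume (2). Let $\Omega^*\supset\Omega$ be a large disc, and put
$$\Omega^t=(1-t)\Omega+t\Omega^*,\qquad 0\le t\le1.$$
These convex domains contain $\Omega$, so they all satisfy (2). Let $\mathcal S$ be the set of triples $(t,u,\kappa)$ solving (1) in $\Omega^t$ with the given $I$.

By Section 2, every sequence in $\mathcal S$ has a convergent subsequence, whose limit has mass $I$ and $\kappa\ge0$. The case $\kappa=0$ would contradict (2). So $\mathcal S$ is compact.

*Local structure.* Fix $(t_0,u_0,\kappa_0)\in\mathcal S$ and a smooth domain $\Omega'$ with $\{u_0\ge0\}\Subset\Omega'\Subset\Omega^{t_0}$. By (C2) and the maximum principle, nearby points of $\mathcal S$ correspond to solutions $(v,\kappa)\in W^{2,r}(\Omega')\times\mathbb R$, near $(0,\kappa_0)$, of
$$\Delta u_v+f(u_v)=0\ \text{ in }\Omega',\qquad u_v+\kappa=R_{\Omega^t}f(u_v)\ \text{ on }\partial\Omega',\qquad\int f(u_v)=I.$$
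Here we take $X=0$ near $\partial\Omega'$.

This system is smooth in $(v,\kappa)$. It and its derivative depend continuously on $t$, since the Green functions do so away from the diagonal and the boundary. The linearization is a compact perturbation of a Dirichlet problem, with one extra unknown and one extra equation. So it is Fredholm of index zero.

For a kernel element $(v,\dot\kappa)$, the function $\eta=\omega v$ extends to $\Omega^{t_0}$ as $-\dot\kappa+R_{\Omega^{t_0}}(V\eta)$ and satisfies the hypotheses of Proposition 11. The kernel is therefore trivial, and the projection $\mathcal S\to[0,1]$ is a local homeomorphism. Since $\mathcal S$ is compact, the number of solutions is independent of $t$.

*The disc.* For a solution in $\Omega^*$, the angular derivative of $u$ satisfies the hypotheses of Proposition 11. So $u$ is radial. By (14), $I$ determines $M$, and the radius then determines $\kappa$, which is positive when the disc is large. Thus there is exactly one solution in $\Omega^*$, and hence exactly one in $\Omega$. ∎
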